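\documentclass[12pt]{amsart}
\usepackage{amsmath, amscd, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\Span}{\mathrm{Span}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Grass}{\mathrm{Grass}}
\newcommand{\sk}{\mathrm{sk}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
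\newcommand{\orb}{\mathrm{orb}}
\DeclareMathOperator*{\colim}{colim}

\title{Quotient Maps and Equivariant Cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper constructs multiplicative quotient maps in equivariant complex cobordism. For every finite group $G$ and every $G$-space $X$ we obtain a homomorphism $MU^G_*(X)\to MU_*(X/G)$. It is the usual one for free actions, and it commutes with induction, inflation and products. All these homomorphisms come from one $E_\infty$ retraction of the homotopical orbifold cobordism spectrum onto $MU$. No prime is inverted and no resolution of singularities is used. As an application, the $G$-typical Witt vectors of the cobordism ring form a direct summand of equivariant cobordism.
\end{abstract}
\maketitle

\section{Introduction}

Dress and Siebeneicher have identified the Burnside ring of a finite group $G$ with the ring $\W_G(\Z)$ of $G$-typical Witt vectors \cite{DS}. Brun carried much of this picture over from finite $G$-sets to unitary $G$-manifolds \cite{Brun}. Using restriction, transfer, norm and fixed points, he embedded the Witt vectors of the cobordism ring in equivariant cobordism.

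One operation on $G$-sets is missing from this list, namely the passage to orbits. The orbit space of a unitary $G$-manifold is singular, so it has no evident cobordism class. The same difficulty arises whenever one wants an integral cobordism class for a moduli space whose points have finite automorphism groups. Such moduli spaces are built from products of smaller ones, so the classes ought to be multiplicative.

The main result of this paper says that a multiplicative orbit operation exists. We write $MU^G_*$ for tom Dieck's homotopical equivariant cobordism \cite{tD}.

\begin{thm}\label{thmquot}
For all finite groups $G$ there are $MU_*$-linear transformations of homology theories on $G$-CW complexes
$$q_G\colon MU^G_*(X)\to MU_*(X/G)$$
with the following properties.
\begin{enumerate}
\item If $G$ acts freely on $X$, then $q_G$ is the standard isomorphism.
\item For $H\le G$, the induction isomorphism $MU^H_*(X)\cong MU^G_*(G\times_HX)$ identifies $q_H$ with $q_G$.
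\item For a surjection $\alpha\colon G\to G'$ we have $q_G\circ\alpha^*=q_{G'}$.
\item For $x\in MU^G_*(X)$ and $y\in MU^H_*(Y)$ we have
$$q_{G\times H}(x\times y)=q_G(x)\times q_H(y).$$
\end{enumerate}
\end{thm}

This is a consequence of a statement about ring spectra. Let $\Orb$ be the category of classifying groupoids $BG$ of finite groups and faithful functors. The fixed point spectra $MU^G$ form a diagram on $\Orb$ by means of the transfers. The external product makes
$$MU^{\orb}=\colim_{BG\in\Orb}MU^G$$
an $E_\infty$-algebra over $MU$.

\begin{thm}\label{thmorb}
The unit $MU\to MU^{\orb}$ has a left inverse as a map of $E_\infty$ ring spectra. The left inverse can be chosen coherently invariant under inflation.
\end{thm}

The spectrum $MU^{\orb}$ is the homotopical counterpart of the bordism theory of stably complex derived orbifolds studied by Pardon \cite{Pardon}. We take the colimit as its definition. A comparison with geometric models is neither carried out nor used here.

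Multiplicative orbit maps were known for other coefficients. Rationally one integrates over the orbifold, and in $K$-theory one takes invariants of representations. For $K(n)$-local theories one uses the vanishing of Tate cohomology, as Abouzaid, McLean and Smith do in \cite{AMS}. For integral homology there are the Euler cycles of Bai and Xu \cite{BX}, which follow a proposal of Fukaya and Ono \cite{FO}.

The closest earlier result is due to Abouzaid and Bai \cite{AB}. They split the map from complex bordism to complex derived orbifold bordism, and the transfer from $MU$ to $G$-equivariant bordism, as maps of homology theories. Their splittings come from resolution algorithms, and such algorithms do not in general commute with products. We know of no earlier multiplicative splitting with values in $MU$, even on homotopy groups. What is new in the two theorems above is the multiplicativity, together with a proof that needs no resolution.

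Let $MP$ be the periodic cobordism spectrum and let $\U_*$ and $\U^G_*$ be the geometric unitary cobordism rings. The quotient maps sharpen the two embedding theorems of \cite{Brun}.

\begin{thm}\label{thmwitt}
Brun's embeddings $\W_G(\pi_0MP)\to\pi_0^GMP$ and $\W_G(\U_*)\to\U^G_*$ are split injective as homomorphisms of abelian groups.
\end{thm}

The proof of Theorem \ref{thmorb} has two parts. We filter by the size of $G$ and show that, once transfers and inflations are divided out, what remains is a \emph{free} $E_\infty$-algebra. Its generators are indexed by indecomposable pairs $(V,W)$ of representations, which play the roles of tangent space and obstruction space. This gives a decomposition into $E_\infty$-cells, in the manner of Galatius, Kupers and Randal-Williams \cite{GKRW}. The obstruction to extending a retraction over a cell is then a class of odd degree in $MU^*(BK)$ for a compact Lie group $K$. We have no control over these groups. However, scalar multiplication on the tangent space forces the obstruction to be annihilated by a power series which is not a zero divisor. This is a parametrized form of the classical argument that a unitary manifold with a fixed point free circle action bounds; compare \cite{tD} and \cite{Ossa}.

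The paper is organized as follows. Section \ref{secmackey} recalls global Mackey functors. In Section \ref{secgeo} we decompose the geometric fixed points of $MU$, and in Section \ref{secfree} we find the free generators. Section \ref{seccircle} contains the vanishing of the obstructions. Theorems \ref{thmquot} and \ref{thmorb} are proved in Section \ref{secconstr} and Theorem \ref{thmwitt} in Section \ref{secwitt}. Section \ref{secfil} is an appendix with the formal properties of our filtration.

\section{Global Mackey Functors}\label{secmackey}

We work with $\infty$-categories, so colimits are homotopy colimits. Our model for $MU$ is the commutative orthogonal ring spectrum of \cite[Section 6.1]{Schwede}, the degree zero summand of $MP$. For every compact Lie group $L$ its underlying $L$-spectrum $MU_L$ is that of tom Dieck. Complex $L$-vector bundles $V$ have Thom classes and Euler classes $e(V)$. These are multiplicative, and they are natural for pull-back and for restriction along all continuous homomorphisms.

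Let $\Span$ be the $\infty$-category whose objects are the finite groupoids and whose morphisms from $X$ to $Y$ are the diagrams $X\leftarrow Z\to Y$ with $Z\to Y$ faithful. It is symmetric monoidal under the cartesian product of groupoids. We use the following description of global spectra as Mackey functors.

\begin{thm}\label{thmmackey}
There is a lax symmetric monoidal functor $E$ from $\Span$ to spectra with $E(BG)=MU^G$. Backward maps act by restriction, forward maps act by transfer, and the monoidal structure is the external product. The restriction of $E$ to spans of finite $G$-sets is the spectral Mackey functor of the ring $G$-spectrum $MU_G$.
\end{thm}

Here $E(X)$ is the spectrum of maps of global spectra from $\Sigma^\infty_+X$ to $MU$. The additive statement is due to Lenz \cite{Lenz}; see also \cite{CLL1}. For the products one needs that $X\mapsto\Sigma_+^\infty X$ extends to a symmetric monoidal functor on $\Span^{\mathrm{op}}$. This is an instance of the monoidal universal property of spans in \cite{CLL2}, applied to the categories of $G$-global spectra. For these categories every restriction functor has a left adjoint, which for a faithful map is also a right adjoint \cite{CLL0}.

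Since $E(*)=MU$, we may regard $E$ as taking values in the category $\Mod$ of $MU$-modules. We write $\otimes$ for the smash product over $MU$.

\begin{defn}
The \emph{subquotient category} $\Q\subseteq\Span$ has the connected groupoids as objects. Its morphisms are the spans $X\leftarrow Z\to Y$ in which $Z$ is connected and $Z\to X$ is full.
\end{defn}

A morphism $BG'\to BG$ in $\Q$ thus exhibits $G'$ as a quotient of a subgroup of $G$. It acts on $E$ by an inflation followed by a transfer. Full functors between connected groupoids have connected homotopy fibers and are therefore stable under pull-back. Hence $\Q$ is a symmetric monoidal subcategory of $\Span$. It contains $\Orb$, and the two have the same maximal subgroupoid $i\colon\Q^\simeq\to\Q$. This is the disjoint union of the spaces $B\Aut(BG)$, which have $\pi_1=\mathrm{Out}(G)$ and $\pi_2=Z(G)$.

Let $\ell(G)$ be the number of prime factors of $|G|$, counted with multiplicity. It is additive on products and increases strictly along non-invertible morphisms of $\Q$.

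We give $\Fun(\Q,\Mod)$ and $\Fun(\Q^\simeq,\Mod)$ the Day convolution product. Their commutative algebras are the lax symmetric monoidal functors, and the left Kan extension $i_!$ is symmetric monoidal. From now on $E$ denotes the commutative algebra in $\Fun(\Q,\Mod)$ obtained from Theorem \ref{thmmackey}. We write $F(G)$ for $F(BG)$.

\begin{construction}\label{conbar}
For $F\colon\Q\to\Mod$ let $\Lambda F(G)$ be the colimit of $F(X)$ over all non-invertible morphisms $X\to BG$ in $\Q$. Let $TF(G)$ be the corresponding colimit for $\Orb$, that is, the colimit over the orbits $G/H$ with $H\ne G$. We define $\Phi F$ and $\overline F$ in $\Fun(\Q^\simeq,\Mod)$ by the cofiber sequences
$$\begin{CD}
TF(G)@>>>F(G)@>>>\Phi F(G)\\
@VVV @| @VVV\\
\Lambda F(G)@>>>F(G)@>>>\overline F(G).
\end{CD}$$
For a normal subgroup $N$ of $G$, a proper $G/N$-orbit is also a proper $G$-orbit. Thus the inflations $F(H/N)\to F(H)$ induce a map $\Phi F(G/N)\to\Phi F(G)$, natural in $F$.
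\end{construction}

The next result is formal, and we prove it in Section \ref{secfil}.

\begin{prop}\label{propformal}
\begin{enumerate}
\item The functor $F\mapsto\overline F$ is symmetric monoidal and preserves colimits, and $\overline{i_!C}\simeq C$. The functor $F\mapsto\Phi F$ is lax symmetric monoidal, and the maps $i^*F\to\Phi F\to\overline F$ are monoidal.
\item If $F\to F'$ induces equivalences $\overline F(G)\to\overline{F'}(G)$ for $\ell(G)\le n$, then $F(G)\to F'(G)$ is an equivalence for $\ell(G)\le n$.
\item Suppose given, for every finite group $G$, a module $P(G)$ and a map $P(G)\to\Phi F(G)$. Assume that inflation always gives an equivalence $\bigoplus_{N\trianglelefteq G}P(G/N)\to\Phi F(G)$. Then $P(G)\to\overline F(G)$ is an equivalence for every $G$.
\end{enumerate}
\end{prop}

\section{Geometric Fixed Points}\label{secgeo}

We abbreviate $\Phi E$ to $\Phi$. By Theorem \ref{thmmackey}, $TE(G)$ is the fixed point spectrum of $E\mathcal P_+\wedge MU_G$, where $\mathcal P$ is the family of proper subgroups. So $\Phi(G)$ is the geometric fixed point spectrum of $MU_G$. As an $MU^G$-module it is the localization of $MU^G$ that inverts the Euler classes of the representations without invariants. The action of $\Aut(BG)$, the inflations and the products on $\Phi$ are linear over the rings $MU^G$. They are therefore the maps induced on these localizations.

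Let $L$ be a compact Lie group containing $G$ as a normal subgroup, and put $K=L/G$. The fibration $BL\to BK$ is classified by a map $\kappa\colon BK\to\Q^\simeq$. Along $\kappa$ the spectra $MU^G$ and $\Phi(G)$ acquire actions of $K$, and the first is the residual action on $(MU_L)^G$. For an $MU$-module $M$ with $K$-action and a $K$-space $Z$ we consider the Borel cohomology
$$M^*_K(Z)=\pi_{-*}F(Z_+,M)^{hK}.$$
In particular $(MU^G)^*_K(Z)=MU_L^*(EK\times Z)$. An $L$-vector bundle $V$ over $Z$ has an Euler class in this ring. If $V^G=0$, then $e(V)$ becomes a unit in $\Phi(G)^*_K(Z)$, because it does so at every point of $Z$.

A closed complex $K$-manifold $X$ of complex dimension $d$ has a Borel equivariant fundamental class $\Sigma^{2d}MU\to MU\wedge X_+$. It gives Gysin maps
$$\textstyle\int_X\colon M^*_K(Z\times X)\to M^{*-2d}_K(Z),$$
natural in $M$ and $Z$.

We need tom Dieck's calculation of $\Phi(G)$; see \cite{tD} and also \cite{Sinha}. The space $\prod_{\rho}(\Z\times BU)$, with one factor for each non-trivial irreducible representation $\rho$, classifies virtual $G$-bundles $V-W$ without invariants over trivial $G$-spaces.

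\begin{thm}[tom Dieck]\label{thmtd}
There is an isomorphism
$$\textstyle MU_*\big(\prod_\rho(\Z\times BU)\big)\to\pi_*\Phi(G)$$
which sends the class of $(B,V-W)$ to $\langle e(W)/e(V),[B]\rangle$. It raises degrees by $2(\dim V-\dim W)$.
\end{thm}

\begin{construction}\label{conz}
A \emph{pair} for $G$ consists of two unitary representations $V$ and $W$ with $V^G=W^G=0$. Let $X=X(V,W)$ be the complex manifold of subrepresentations of $V\oplus W$ that are isomorphic to $V$, and let $S$ be the tautological bundle over $X$. Put
$$d=d(V,W)=2(\dim V-\dim W+\dim X),$$
all dimensions being complex. Suppose that the actions of $G$ on $V$ and $W$ extend to a group $L$ as above. Then $K$ acts on $X$, and $S$ is an $L$-bundle. We define
$$z_L(V,W)=\int_X\frac{e(W)}{e(S)}\ \in\ \Phi(G)^{-d}_K(*).$$
This class is natural in $L$. We may always take $L=G\times\Gamma$, where $\Gamma=\Gamma(V,W)$ is the group of unitary $G$-automorphisms of the pair. In that case $\Gamma$ acts trivially on $\Phi(G)$, and the class is a map
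$$z(V,W)\colon\Sigma^dMU\wedge B\Gamma_+\to\Phi(G).$$
\end{construction}

The maps $z(V,W)$ commute with inflation, since Euler classes do. They also commute with products. Indeed, let $(V,W)=(V_1\oplus V_2,W_1\oplus W_2)$ be the \emph{external sum} of pairs for $G_1$ and $G_2$. Then $V_1\oplus W_1$ and $V_2\oplus W_2$ have no irreducible constituent in common. So $X$ and $\Gamma$ are the products of those of the summands, and
\begin{equation}\label{eqprod}
z(V,W)=z(V_1,W_1)\times z(V_2,W_2).
\end{equation}

\begin{lem}\label{lemfred}
For vector bundles $V$ and $W$ of ranks $k$ and $l$ over a closed unitary manifold $B$, let $S$ be the tautological bundle over $\Grass(k,V\oplus W)$. The assignment $(B,V,W)\mapsto(\Grass(k,V\oplus W),S-W)$ induces an isomorphism
$$\bigoplus_{k,l\ge0}MU_{*-2kl}(BU(k)\times BU(l))\to MU_*(\Z\times BU).$$
\end{lem}
\begin{proof}
Fix $k-l$, and model the corresponding component of $\Z\times BU$ by the space of Fredholm operators of this index. It is the increasing union of the open subsets $F_k$ of operators with kernel of dimension at most $k$. We use Koschorke's description of the strata \cite{Koschorke}. The set $F_k\setminus F_{k-1}$ is a closed submanifold of $F_k$. Kernel and cokernel define a homotopy equivalence from it to $BU(k)\times BU(l)$, and its normal bundle is $\Hom(\ker,\mathrm{coker})$. Hence there is a Thom isomorphism
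$$MU_*(F_k,F_{k-1})\cong MU_{*-2kl}(BU(k)\times BU(l)).$$

The projection $S\to W$ is a family of linear maps with index bundle $S-W$. After adding the identity of a Hilbert space and trivializing, it gives a map $\Grass(k,V\oplus W)\to F_k$, unique up to homotopy. The kernel $S\cap V$ has dimension $k$ exactly along the section $S=V$. Near this section $S$ is the graph of a map $a\in\Hom(V,W)$, and the projection is $a$ itself. So the family meets $F_k\setminus F_{k-1}$ transversally in $B$, with kernel $V$ and cokernel $W$. The $k$-th summand therefore lifts to $MU_*(F_k)$ and maps isomorphically to $MU_*(F_k,F_{k-1})$. The lemma follows by induction on $k$.
\end{proof}

\begin{prop}\label{propcells}
The maps $z(V,W)$, summed over the isomorphism classes of pairs for $G$, give an equivalence
$$\bigoplus_{(V,W)}\Sigma^{d(V,W)}MU\wedge B\Gamma(V,W)_+\to\Phi(G).$$
\end{prop}
\begin{proof}
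Write $V=\bigoplus_\rho\rho\otimes V_\rho$ and $W=\bigoplus_\rho\rho\otimes W_\rho$. Then
$$\Gamma=\prod_\rho U(V_\rho)\times U(W_\rho),\qquad X=\prod_\rho\Grass(\dim V_\rho,V_\rho\oplus W_\rho).$$
By the K\"unneth formula, the induced map on homotopy groups is the tensor product over $\rho$ of the isomorphisms of Lemma \ref{lemfred}, followed by the isomorphism of Theorem \ref{thmtd}.
\end{proof}

Call a pair \emph{faithful} if $G$ acts faithfully on $V\oplus W$. Let $P(G)$ be the part of the above sum that is indexed by the faithful pairs.

\begin{cor}\label{corfaithful}
The composite $P(G)\to\Phi(G)\to\overline E(G)$ is an equivalence.
\end{cor}
\begin{proof}
Every pair is inflated from a faithful pair for exactly one quotient $G/N$. So Proposition \ref{propcells} verifies the hypothesis of Proposition \ref{propformal}(3).
\end{proof}

\section{Indecomposable Pairs}\label{secfree}

A faithful pair for a non-trivial group is \emph{indecomposable} if it is not an external sum for any decomposition of the group into two non-trivial factors. Direct product decompositions of finite groups are not unique, but those of faithful pairs are.

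\begin{lem}\label{lemunique}
Let $(V,W)$ be a faithful pair for $G$. Up to order there is exactly one decomposition $G=G_1\times\dots\times G_k$ into non-trivial normal subgroups for which $(V,W)$ is an external sum of indecomposable pairs.
\end{lem}
\begin{proof}
Regard $G$ as a group of operators on $V\oplus W$, and let $I$ be the set of irreducible representations occurring there. For $J\subseteq I$ and $g\in G$, let $g_J$ act as $g$ on the isotypical summands in $J$ and as the identity on the others. Call $J$ split if $g_J\in G$ for all $g\in G$. Since $g_{I\setminus J}=g\,g_J^{-1}$ and $(g_J)_{J'}=g_{J\cap J'}$, the split sets form a Boolean algebra.

A partition of $I$ into non-empty split sets $J_j$ gives a decomposition of $G$ with factors $G_j=\{g_{J_j}\colon g\in G\}$. These factors are non-trivial because there are no invariants, and the pair is an external sum for this decomposition. Conversely, every way of writing the pair as an external sum over non-trivial factors arises from a unique such partition. The summands are indecomposable precisely when the $J_j$ are the atoms of the Boolean algebra.
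\end{proof}

\begin{construction}\label{congen}
Let $c=(G,V,W)$ be a group with an indecomposable pair. Let $L_c$ be the normalizer of $G$ in $U(V)\times U(W)$, and put $K_c=L_c/G$ and $d_c=d(V,W)$. We have the classifying map $\kappa_c\colon BK_c\to\Q^\simeq$ of Section \ref{secgeo}. We define
$$C=\bigoplus_c(\kappa_c)_!\,\Sigma^{d_c}MU\ \in\ \Fun(\Q^\simeq,\Mod),$$
where $c$ runs through the isomorphism classes of such triples and $\Sigma^{d_c}MU$ is the constant functor on $BK_c$. By adjunction the classes $z_{L_c}(V,W)$ define a map $\zeta\colon C\to\Phi$. We write $\overline\zeta\colon C\to\overline E$ for its composite with $\Phi\to\overline E$.
\end{construction}

\begin{thm}\label{thmfree}
The map $\overline\zeta$ exhibits $\overline E$ as the free commutative algebra $\Sym(C)$ in $\Fun(\Q^\simeq,\Mod)$.
\end{thm}
\begin{proof}
The centralizer of $G$ in $U(V)\times U(W)$ is $\Gamma(V,W)$, so there is an exact sequence
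$$1\to Z(G)\to\Gamma(V,W)\to K_c\to\mathrm{Out}(G).$$
The image of the last map is the stabilizer of the isomorphism class of the pair. Therefore the homotopy fiber of $\kappa_c$ over $BG$ is the disjoint union of the spaces $B\Gamma(V',W')$, where $(V',W')$ runs through the $\mathrm{Out}(G)$-orbit of $(V,W)$. It follows that $C(G)$ is the part of $P(G)$ indexed by the indecomposable pairs. By the naturality in Construction \ref{conz}, $\zeta$ is given on it by the maps $z(V',W')$.

The module $C^{\otimes k}(G)$ is the colimit of $C(X_1)\otimes\dots\otimes C(X_k)$ over the space of equivalences $BG\simeq X_1\times\dots\times X_k$. A full functor from $BG$ to a connected groupoid is determined by its kernel up to contractible choice. So this space is the discrete set of ordered decompositions $G=G_1\times\dots\times G_k$. Since $C$ vanishes on the trivial group, only decompositions into non-trivial factors contribute, and on these the symmetric group acts freely. Hence
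$$\Sym(C)(G)\simeq\bigoplus_{\{G_1,\dots,G_k\}}C(G_1)\otimes\dots\otimes C(G_k),$$
the sum being taken over the unordered decompositions into non-trivial factors.

By Lemma \ref{lemunique} and \eqref{eqprod} this is $P(G)$, compatibly with the maps to $\Phi(G)$. As $\Phi\to\overline E$ is a map of algebras, Corollary \ref{corfaithful} finishes the proof.
\end{proof}

\section{Circle Actions}\label{seccircle}

Let $\T$ be the circle group, let $\lambda$ be its standard character, and let $t\in MU^2(B\T)$ be the Euler class of $\lambda$. The Euler class of $\lambda^m$ is the $m$-series $[m](t)$ of the universal formal group law.

\begin{lem}\label{lemregular}
If $B$ is a finite complex and $m\ge1$, then multiplication by $[m](t)$ is injective on $MU^*(B\times B\T)=MU^*(B)[[t]]$.
\end{lem}
\begin{proof}
By Landweber's filtration theorem \cite{La2}, $MU^*(B)$ has a finite filtration whose quotients are shifts of modules $MU^*/I$. Here each $I$ is zero or an ideal $(p,v_1,\dots,v_{n-1})$ with $n$ finite. The ring $(MU^*/I)[[t]]$ is a domain. In it $[m](t)\ne0$, because the formal group law over the field of fractions has characteristic zero or finite height. Forming power series is an exact functor, so the lemma follows.
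\end{proof}

\begin{thm}\label{thmvanish}
Let $G\trianglelefteq L$, $K$ and $(V,W)$ be as in Construction \ref{conz}. Let $\theta\colon\Phi(G)\to\Sigma MU$ be a map of $MU$-modules with $K$-action, the action on the target being trivial. Suppose that the composite of $\theta$ with $MU^G\to\Phi(G)$ is equivariantly null-homotopic. Then
$$\theta(z_L(V,W))=0\quad\text{in }MU^*(BK).$$
\end{thm}
\begin{proof}
Write $EK$ as an increasing union of closed free $K$-manifolds $Z$. For a compact Lie group $K$ the group $MU^*(BK)$ has no non-zero elements of infinite skeletal filtration \cite{La1}. So it is enough to prove vanishing in each $MU^*(Z/K)$.

Put $Y=Z\times X(V,W)$ and $B=Y/K$. Since $\theta$ commutes with Gysin maps, it suffices to show that $\theta(y)=0$ in $MU^*(B)$, where
$$y=e(W)/e(S)\in\Phi(G)^*_K(Y).$$
We enlarge $L$ to $L\times\T$, with $\T$ acting trivially on $Y$ and on $W$, and consider
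$$y'=e(W)/e(S\otimes\lambda)\in\Phi(G)^*_{K\times\T}(Y).$$
This class restricts to $y$. So it suffices to show that $\theta(y')=0$ in
$$MU^*_{K\times\T}(Y)=MU^*(B)[[t]].$$

Let $m=|G|$, and let $Y'$ be the unit sphere bundle of $S\otimes\lambda$. It is a compact $L\times\T$-manifold. Suppose that $(g,\tau)$ fixes a point of $Y'$. Then $g\in G$, because $K$ acts freely on $Y$. Moreover $\tau^{-1}$ is an eigenvalue of $g$, so $\tau^m=1$. Thus $\lambda^m$ is trivial on every isotropy group of $Y'$. Each orbit therefore has an invariant neighborhood over which $\lambda^m$ has a nowhere vanishing equivariant section. By compactness a direct sum of $r$ copies of $\lambda^m$ has such a section over all of $Y'$, for some $r$.

It follows that $e(\lambda^m)^r$ vanishes on $Y'$. The Gysin sequence of $S\otimes\lambda$ in genuine $L\times\T$-equivariant cobordism gives a class $a\in MU^*_{L\times\T}(Y)$ with
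$$e(\lambda^m)^r=e(S\otimes\lambda)\,a.$$
In $\Phi(G)^*_{K\times\T}(Y)$ this yields
$$[m](t)^r\,y'=e(W)\,a.$$
The right hand side comes from $(MU^G)^*_{K\times\T}(Y)$, so it is annihilated by $\theta$. Since $\theta$ is linear over $MU^*(B)[[t]]$, we obtain $[m](t)^r\,\theta(y')=0$. Lemma \ref{lemregular} now gives $\theta(y')=0$.
\end{proof}

\section{Constructing Quotient Maps}\label{secconstr}

Let $\underline{MU}$ be the constant commutative algebra in $\Fun(\Q,\Mod)$.

\begin{thm}\label{thmmain}
There is a map $q\colon E\to\underline{MU}$ of commutative algebras in $\Fun(\Q,\Mod)$.
\end{thm}
\begin{proof}
Write $C=\bigoplus_{n\ge1}C_n$, where $C_n$ is concentrated on the groups with $\ell(G)=n$. Let $A_0$ be the unit of $\Fun(\Q,\Mod)$. We construct maps of commutative algebras
$$A_0\to A_1\to A_2\to\dots\to E$$
together with equivalences $\overline{A_n}\simeq\Sym(C_1\oplus\dots\oplus C_n)$ over $\overline E$, and compatible algebra maps $q_n\colon A_n\to\underline{MU}$. Given such an equivalence, Theorem \ref{thmfree} and Proposition \ref{propformal}(2) show that $A_n\to E$ is an equivalence on the groups with $\ell(G)\le n$. So $E$ will be the colimit of the $A_n$, and the $q_n$ will define $q$. For $n=0$ there is nothing to construct.

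Suppose that we have $A_{n-1}$ and $q_{n-1}$. On the groups with $\ell(G)=n$ the map $\Lambda A_{n-1}\to\Lambda E$ is an equivalence. On these groups we therefore have a map
$$\partial\colon\Sigma^{-1}\overline E\to\Lambda E\simeq\Lambda A_{n-1}\to i^*A_{n-1}.$$
Put $b=\partial\circ\Sigma^{-1}\overline\zeta\colon\Sigma^{-1}C_n\to i^*A_{n-1}$. We define $A_n$ by the push-out of commutative algebras
$$\begin{CD}
\Sym(i_!\Sigma^{-1}C_n)@>b>>A_{n-1}\\
@VVV @VVV\\
A_0@>>>A_n,
\end{CD}$$
in which the left hand map sends the generators to zero. The cofiber sequence $\Lambda E\to i^*E\to\overline E$ gives a null-homotopy of the image of $b$ in $i^*E$, and hence a map $A_n\to E$.

By Proposition \ref{propformal}(1), $\overline{A_n}$ is the analogous push-out along the map $\Sigma^{-1}C_n\to\overline{A_{n-1}}$. This map has a canonical null-homotopy, since $b$ factors through $\Lambda A_{n-1}$. Hence
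$$\overline{A_n}\simeq\overline{A_{n-1}}\otimes\Sym(C_n).$$
The resulting map $C_n\to\overline E$ is the difference of the two null-homotopies. By the construction of $\partial$ it is $\overline\zeta$ up to a sign, which we absorb in the equivalence.

It remains to extend $q_{n-1}$ over $A_n$. For this we need a null-homotopy of $q_{n-1}\circ b$. By the definition of $C_n$, the homotopy class of this map consists of one element of $MU^{1-d_c}(BK_c)$ for each $c=(G,V,W)$ with $\ell(G)=n$. That element is $\theta(z_{L_c}(V,W))$, where $\theta$ is the $\Aut(BG)$-equivariant composite
$$\Phi(G)\to\overline E(G)\xrightarrow{\Sigma\partial}\Sigma A_{n-1}(G)\xrightarrow{\Sigma q_{n-1}}\Sigma MU.$$
The restriction of $\theta$ to $MU^G$ is equivariantly null-homotopic, because already $E(G)\to\overline E(G)\to\Sigma\Lambda E(G)$ is. By Theorem \ref{thmvanish} all these elements vanish, so $q_n$ exists.
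\end{proof}

\begin{proof}[Proof of Theorem \ref{thmorb}]
The colimit functor $\Fun(\Q,\Mod)\to\Mod$ is symmetric monoidal, and its right adjoint takes $MU$ to $\underline{MU}$. So $q$ corresponds to a map $\colim_\Q E\to MU$ of $E_\infty$-algebras over $MU$. The composite
$$MU^{\orb}\to\colim_\Q E\to MU$$
is again such a map, and hence it is left inverse to the unit. Coherent invariance under inflation means precisely that it factors through $\colim_\Q E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmquot}]
For a $G$-CW complex $X$ let $\CO_X$ be the $\infty$-category of $G$-maps $G/H\to X$. There are natural equivalences
$$\colim_{\CO_X}MU^H\simeq(MU_G\wedge X_+)^G,\qquad|\CO_X|\simeq X/G.$$
Indeed, all four functors of $X$ preserve colimits. For an orbit $X$ the category $\CO_X$ has a terminal object, and the first equivalence is the Wirthm\"uller isomorphism. Restricting $q$ along $\CO_X\to\Orb\subseteq\Q$ and taking colimits gives a natural map of $MU$-modules
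$$(MU_G\wedge X_+)^G\to MU\wedge(X/G)_+.$$
We define $q_G$ to be the induced map on homotopy groups.

If $X$ is free, then only the trivial group occurs in $\CO_X$. There $q$ is the identity, since it is unital. This proves (1). The equivalence $\CO_X\simeq\CO_{G\times_HX}$ over $\Orb$ gives (2).

For (3), the map $\alpha^*$ is induced by the functor $\CO_X\to\CO_{\alpha^*X}$ and the inflations $MU^H\to MU^{\alpha^{-1}(H)}$. These inflations are morphisms of $\Q$, so $q$ is natural for them. Finally, the product in (4) is induced by the functor $\CO_X\times\CO_Y\to\CO_{X\times Y}$ and the monoidal structure of $E$, and $q$ is monoidal.
\end{proof}

The maps $q_G$ provide a multiplicative substitute for the resolution of quotient singularities.

\begin{cor}
Every closed unitary $G$-manifold $M$ of dimension $n$ has a class $[M/G]\in MU_n(M/G)$, and
$$[(M\times M')/(G\times G')]=[M/G]\times[M'/G'].$$
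Its image in $MU_n$ depends only on the equivariant cobordism class of $M$. If the free orbits are dense, then $[M/G]$ lifts the fundamental class in $H_n(M/G;\Z)$.
\end{cor}
\begin{proof}
Apply $q_G$ to the fundamental class in $MU^G_n(M)$. Only the last statement needs an argument. Collapsing onto a neighborhood of a free orbit gives a $G$-map $M_+\to G_+\wedge S^n$. Naturality and Theorem \ref{thmquot}(1) show that $[M/G]$ has local degree one at every free orbit. This characterizes the fundamental class.
\end{proof}

\begin{remark}
The map $q$ is not unique. The null-homotopies available at a cell $c$ form a torsor under $MU^{-d_c}(BK_c)$, and the proof of Theorem \ref{thmmain} shows that every choice can be continued. The complex structure is essential. In unoriented cobordism the free $\Z/2$-orbit bounds an interval, so no map can satisfy (1) and be natural for the projection $\Z/2\to*$.
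\end{remark}

\section{Witt Vectors}\label{secwitt}

We recall the constructions of \cite{Brun}. The space $MP(U)$ is the Thom space of the tautological bundle over the Grassmannian of all subspaces of $U\oplus U$. Replacing an $H$-invariant subspace by its fixed subspace defines a map $MP(U)^H\to MP(U^H)$, and thereby a homomorphism $r^H\colon\pi_0^HMP\to\pi_0MP$. It satisfies $r^H\circ N_e^H=\id$, where $N_e^H$ is the norm. An element $\alpha$ of $\W_G(\pi_0MP)$ has a coordinate $\alpha_K\in\pi_0MP$ for each conjugacy class of subgroups. Brun's embedding is the ring homomorphism
$$\tau(\alpha)=\sum_{[K]}\tr_K^G\,N_e^K(\alpha_K).$$

\begin{proof}[Proof of Theorem \ref{thmwitt}]
Let $H\le G$, and let $W_H$ be its Weyl group. The map $MP(U)^H\to MP(U^H)$ is $W_H$-equivariant. So it defines a map of $W_H$-spectra from the geometric $H$-fixed points of $MP$ to $MP$, and hence a homomorphism
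$$\rho^H\colon\pi_0^GMP\to\pi_0^{W_H}MP.$$
If $H$ is not subconjugate to $K$, then $(G/K)^H$ is empty and $\rho^H\circ\tr_K^G=0$. Since $(G/H)^H=W_H$, we also have $\rho^H\circ\tr_H^G=\tr_e^{W_H}\circ r^H$.

The group $\pi_0^{W_H}MP$ is the direct sum of the groups $MU^{W_H}_{2k}$, and we apply $q_{W_H}$ to each summand. By Theorem \ref{thmquot}, $q_{W_H}\circ\tr_e^{W_H}$ is the identity. The maps $w_H=q_{W_H}\circ\rho^H$ assemble to an additive map
$$w\colon\pi_0^GMP\to\prod_{[H]}\pi_0MP,$$
and
$$w_H(\tau(\alpha))=\alpha_H+\sum_{[K]>[H]}w_H\big(\tr_K^GN_e^K(\alpha_K)\big).$$
This triangular system can be solved for $\alpha$ by descending induction on $[H]$. So $w\circ\tau$ is an additive bijection, and $(w\circ\tau)^{-1}\circ w$ is an additive left inverse of $\tau$.

The geometric embedding of \cite{Brun} is given by the same formula. There each $\alpha_K$ is represented by a chosen formal difference of manifolds, the norm is induced by the $K$-fold cartesian power, and the transfer is induction. The above argument applies with $w_H[M]=q_{W_H}[M^H]$, where $M^H$ is regarded as a unitary $W_H$-manifold.
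\end{proof}

\section{Filtered Objects}\label{secfil}

This appendix proves Proposition \ref{propformal}. Left Kan extension along the symmetric monoidal functor $(\id,\ell)\colon\Q\to\Q\times(\N,\le)$ turns $F\colon\Q\to\Mod$ into a filtered object, with
$$\sk_nF(G)=\colim_{X\to BG,\ \ell(X)\le n}F(X).$$
Thus $\sk_nF(G)=F(G)$ for $n\ge\ell(G)$, and $\sk_{\ell(G)-1}F(G)=\Lambda F(G)$. Writing $\gr_n=\sk_n/\sk_{n-1}$, we get $\overline F(G)=\gr_{\ell(G)}F(G)$.

Let $\overline F_n$ be the part of $\overline F$ concentrated on the groups with $\ell(G)=n$. The functor $\gr_nF$ is left Kan extended from the groups with $\ell(G)\le n$, and it vanishes on those with $\ell(G)<n$. Hence
\begin{equation}\label{eqgr}
\gr_nF\simeq i_!\overline F_n.
\end{equation}

\begin{lem}\label{lemphi}
For $C\colon\Q^\simeq\to\Mod$, inflation gives an equivalence
$$\bigoplus_{N\trianglelefteq G}C(G/N)\to\Phi(i_!C)(G).$$
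\end{lem}
\begin{proof}
Both sides preserve colimits, so we may take $C=MU\wedge\Q^\simeq(X,-)_+$. Then $i_!C=MU\wedge\Q(X,-)_+$. Restricted to $G$-orbits, $\Q(X,-)$ is the colimit of the functors represented by the orbits $G/H$, taken over the groupoid of orbits $G/H$ equipped with a full functor $BH\to X$.

The construction $\Phi$ annihilates the functor represented by $G/H$ if $H\ne G$, and takes the one represented by $G/G$ to $MU$. So $\Phi(i_!C)(G)$ is the free $MU$-module on the space of full functors $BG\to X$. Sorted by kernels, this space is the disjoint union of the spaces $\Q^\simeq(X,B(G/N))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propformal}]
(1) The functors $\sk$ and $\gr$ are symmetric monoidal and preserve colimits; for $\gr$ see \cite[Section 5]{GKRW}. Restriction along $(i,\ell)\colon\Q^\simeq\to\Q\times\N$ is lax symmetric monoidal and preserves colimits. So $F\mapsto\overline F$ has these two properties as well, and $i^*F\to\overline F$ is monoidal. The same construction for $\Orb$ yields $\Phi$, and the inclusion $\Orb\subseteq\Q$ yields the monoidal map $\Phi F\to\overline F$.

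If $C$ is concentrated on the groups with $\ell(G)=n$, then $\sk_m(i_!C)$ is zero for $m<n$ and equal to $i_!C$ for $m\ge n$. Hence the monoidal transformation $C\to\overline{i_!C}$ is an equivalence for every $C$. Since $i_!$ is symmetric monoidal, the lax structure maps of $F\mapsto\overline F$ are equivalences on the image of $i_!$. This image generates under colimits, so they are always equivalences.

(2) The module $\Lambda F(G)$ depends only on the values of $F$ on groups with smaller $\ell$. The claim follows by induction from the cofiber sequence defining $\overline F(G)$.

(3) We argue by induction on $n=\ell(G)$. If $\ell(G/N)=m$, then $\Phi F(G/N)=\Phi(\sk_mF)(G/N)$, so inflation takes $P(G/N)$ to $\Phi(\sk_mF)(G)$. We obtain a filtered map
$$\bigoplus_{N\ne1}P(G/N)\to\Phi(\sk_{n-1}F)(G).$$
By \eqref{eqgr} and Lemma \ref{lemphi}, on the $m$-th filtration quotient it is the sum of the maps $P(G/N)\to\overline F(G/N)$ with $\ell(G/N)=m$. These are equivalences by induction, so the filtered map is an equivalence. The same two statements give a cofiber sequence
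$$\Phi(\sk_{n-1}F)(G)\to\Phi F(G)\to\overline F(G).$$
By hypothesis its middle term is the sum of the first term and $P(G)$. Therefore $P(G)\to\overline F(G)$ is an equivalence.
\end{proof}

\end{document}
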